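# Voisin's conjecture on zero-cycles holds for all elliptic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Voisin conjectured that on a smooth projective complex surface $X$, the alternating product of more than $p_g(X)$ Albanese-trivial zero-cycles vanishes. We prove this for every surface with a genus one fibration, for all values of $p_g$. In particular, $a\times b=b\times a$ for degree-zero zero-cycles on every elliptic K3 surface, and hence on every projective K3 surface of Picard number at least $5$. On an arbitrary projective K3 surface, all sufficiently long alternating products vanish. The proof realizes the exterior powers of the motive of $X$, at the level of zero-cycles, in explicit uniruled varieties of $2\times2$ polynomial matrices.

## 1. Introduction

We work over $\mathbb C$. For a smooth projective surface $X$, let $T(X)\subset \mathrm{CH}_0(X)$ be the group of degree-zero cycles with trivial Albanese image.

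**Conjecture (Voisin [V1]; see [L2, Conjecture 1.1]).** *If $n>p_g(X)$ and $a_1,\dots,a_n\in T(X)$, then*
$$\sum_{\sigma\in\mathfrak S_n}\operatorname{sgn}(\sigma)\,a_{\sigma(1)}\times\dots\times a_{\sigma(n)}=0\quad\text{in }\mathrm{CH}_0(X^n).\tag{$V_n$}$$

For $p_g=0$ this is Bloch's conjecture. For a K3 surface it says that $a\times b=b\times a$ for all zero-cycles $a,b$ of degree zero.

### Previous results

For $p_g=0$, Bloch, Kas and Lieberman [BKL] proved the conjecture for surfaces not of general type. A proof for all surfaces with $p_g=0$ is announced in [O1]. For $p_g>0$, to my knowledge, only special families were known.

- Voisin treated abelian surfaces, Kummer surfaces and a 10-dimensional family of K3 surfaces ([V1], [V2, §4.3.5]).
- Laterveer [L1] treated, among others, Kunev surfaces, K3 surfaces of Picard number at least 19, and certain 11-dimensional families of K3 surfaces of Picard number 9. His examples with larger $p_g$ in [L2] reduce to abelian varieties.
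- Bolognesi and Laterveer [BL] treated a 9-dimensional family of K3 surfaces with an automorphism of order 3.
- By [L1], the conjecture holds for a K3 surface with finite-dimensional motive and algebraic Kuga–Satake correspondence. This applies to the 4-dimensional families of Picard number 16 in [FF, Theorem L] and [Gu]. Both hypotheses are open in general; a preprint claiming the second for all K3 surfaces [O2] was withdrawn.

### New results

**Theorem A.** *Let $X$ be a smooth projective surface with a morphism to a curve whose general fibre is a curve of genus one. Then $(V_n)$ holds for all $n>p_g(X)$.*

No section is assumed, and the base curve and the singular fibres are arbitrary. The motive of $X$ is not assumed to be finite-dimensional.

**Corollary B.**

1. *Voisin's conjecture holds for every projective elliptic K3 surface, in particular for every projective K3 surface of Picard number at least $5$.*
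2. *It holds for every surface not of general type, except possibly those birational to a K3 surface with no elliptic fibration.*
3. *For every projective K3 surface, $(V_n)$ holds for all sufficiently large $n$.*

Elliptic K3 surfaces form a dense union of 18-dimensional families in each 19-dimensional moduli space of polarized K3 surfaces. We do not prove $(V_2)$ for the very general polarized K3 surface.

We also obtain a case of the generalized Hodge conjecture.

**Corollary C.** *For $X$ and $n$ as in Theorem A, the Hodge structure $\bigwedge^nH^2(X,\mathbb Q)\subset H^{2n}(X^n,\mathbb Q)$ is supported on a divisor of $X^n$.*

The method also proves the higher-dimensional form of Voisin's conjecture, stated in [L1], for Schoen's Calabi–Yau threefolds [Sc], which have 19 moduli.

**Theorem D.** *Let $X_1,X_2\to\mathbb P^1$ be relatively minimal rational elliptic surfaces with sections, non-constant $j$-invariants and disjoint discriminants. Put $X=X_1\times_{\mathbb P^1}X_2$. Then $a\times b=-b\times a$ in $\mathrm{CH}_0(X\times X)$ for all zero-cycles $a,b$ of degree zero.*

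### The idea

Let $X\to\mathbb P^1$ be the elliptic K3 surface $y^2=x^3-3Ax+2B$. The cycles $a\times b-b\times a$ live on the quotient of $X\times X$ by $(u,v)\mapsto(-v,u)$. This fourfold is fibred over $\operatorname{Sym}^2\mathbb P^1=\mathbb P^2$ in Kummer surfaces of products $E_1\times E_2$. It has multiple fibres along a conic, and it is not uniruled.

Replace each Kummer surface by Inose's K3 surface [In],
$$y^2=x^3-3A_1A_2\,x+2B_1B_2+v+\frac{(B_1^2-A_1^3)(B_2^2-A_2^3)}{v}.$$
This removes the multiple fibres, as passing to the Jacobian does in [BKL]. The new fourfold is birational to a hypersurface of degree $24$ in $\mathbb P(1,1,1,4,6,12)$. The weights add up to $25$, so it is uniruled.

For general $n$ we construct an analogue $W$ of Inose's surface, attached to an *unordered* set of $n$ elliptic curves (§§2–3). Its description by matrices follows Mumford's description of hyperelliptic Jacobians [Mu]. In §4 we prove that the relevant families of such varieties are uniruled. In §§5–6 we deduce the results above.

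From now on Chow groups have rational coefficients. Nothing is lost, since Albanese kernels are torsion-free [Ro].

## 2. Polynomial matrices

Fix a constant volume form on each vector space that occurs. Let $F:V\to V'$ be a polynomial map. Where $F$ is submersive, its fibres carry a *residue form*: the restriction of any $\nu$ with $\mathrm{vol}_V=\nu\wedge F^*\mathrm{vol}_{V'}$.

The symbol $\doteq$ means equality up to a nonzero constant **that depends only on $n$**.

Let $P_a$ be the space of polynomials in $s$ of degree at most $a$. For $n\ge1$ put $m=\lfloor n/2\rfloor$ and $k=\lfloor (n-1)/2\rfloor$, so that $m+k=n-1$. Define
$$M_n=\left\{\phi=\begin{pmatrix}p&q\\ r&p'\end{pmatrix}:\ p,p'\in P_m,\ q\in P_{k+1},\ r\in P_k\right\}.$$
Equivalently, the $(i,j)$ entry has degree at most $(n+j-i)/2$. Thus $\dim M_n=2n+3$, $M_aM_b\subset M_{a+b}$, and $\det M_n\subset P_n$.

**Lemma 2.1.** *Every fibre of $\det:M_n\to P_n$ has dimension at most $n+2$.*

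*Proof.* By homogeneity and semicontinuity it suffices to treat the fibre $pp'=qr$.

If an entry vanishes, then $pp'=qr=0$. This locus has dimension at most $(m+1)+(k+2)=n+2$.

Otherwise, unique factorization gives $p=f_1f_3$, $q=f_1f_4$, $r=f_2f_3$, $p'=f_2f_4$, where $\sum\deg f_i\le\min(2m,2k+1)=n-1$. Rescaling $(f_1,f_2)$ and $(f_3,f_4)$ inversely does not change $\phi$. So there are at most $(n-1)+4-1=n+2$ parameters. ∎

Put $e_0=(0,1)^t$ and $e_1=(1,1)^t$. Let $R_n\subset M_n$ be the subspace defined by the two linear forms
$$l_i(\phi)=e_i\wedge\phi(i)e_i\qquad(i=0,1).$$
Then $\dim R_n=2n+1$ and $R_aR_b\subset R_{a+b}$.

For $\phi\in R_n$, let $\alpha,\alpha'$ be the eigenvalues of $\phi(0)$ on $\mathbb Ce_0$ and on $\mathbb C^2/\mathbb Ce_0$. Define $\beta,\beta'$ in the same way from $\phi(1)$ and $e_1$. These four functions are multiplicative. The elements of $R_1$ are
$$\phi=\begin{pmatrix}\alpha'&(\beta-\alpha')s\\ \beta-\alpha&\alpha\end{pmatrix},\qquad \alpha+\alpha'=\beta+\beta',\qquad \det\phi=\alpha\alpha'(1-s)+\beta\beta's.\tag{1}$$

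For $D\in P_n$, let $V_D=\{\phi\in R_n:\det\phi=D\}$, with residue form $\nu_D$. For $n=1$, the coordinates $t=\operatorname{tr}\phi$, $\alpha$, $\beta$ give
$$\nu_d\doteq\frac{dt}{(\alpha-\alpha')(\beta-\beta')}.\tag{2}$$

**Lemma 2.2.** *Let $d_1,\dots,d_n\in P_1$ be pairwise linearly independent, and put $D=\prod d_i$. Suppose that $\det:R_1\to P_1$ is submersive at $\phi_i\in V_{d_i}$ for each $i$. Then $\det:R_n\to P_n$ is submersive at $\phi_1\cdots\phi_n$. At such points the multiplication map $\prod V_{d_i}\to V_D$ satisfies*
$$\mathrm{mult}^*\nu_D\doteq\nu_{d_1}\wedge\dots\wedge\nu_{d_n}.$$

*Proof.* Multiplication $P_1^n\to P_n$ is submersive at $(d_i)$. Since $\det$ is multiplicative, the first assertion follows. For the second, by induction it suffices to treat $R_{n-1}\times R_1\to R_n$.

Let $b:F_1\times F_2\to F$ be a bilinear map with $\dim F=\dim F_1+\dim F_2-1$. Let $\varepsilon$ be the difference of the two Euler vector fields. It is tangent to the fibres of $b$, so
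$$b^*\mathrm{vol}_F=J_b\cdot\iota_\varepsilon(\mathrm{vol}_{F_1}\wedge\mathrm{vol}_{F_2})$$
for a polynomial $J_b$ of bidegree $(\dim F_2-1,\dim F_1-1)$. For the multiplication $P_{n-1}\times P_1\to P_n$, Sylvester's formula gives $J_b\doteq\operatorname{Res}$, the resultant. Write $J$ for the polynomial attached to $R_{n-1}\times R_1\to R_n$. We claim that
$$J(\psi,\phi)\doteq\operatorname{Res}(\det\psi,\det\phi).\tag{3}$$
Both sides have bidegree $(2,2n-2)$.

Fix a general $\phi\in R_1$. Let $s_0\ne0,1$ be the root of $\det\phi$, and let $v$ span $\ker\phi(s_0)$. Define $\mathrm{ev}:R_n\to\mathbb C^2$ by $\theta\mapsto\theta(s_0)v$. The space $R_1$ contains
$$\begin{pmatrix}1&0\\0&1\end{pmatrix},\qquad\begin{pmatrix}0&s\\1&0\end{pmatrix},\qquad\begin{pmatrix}1&-s\\0&0\end{pmatrix},$$
and the last two have no common eigenvector at $s=s_0$. So $\mathrm{ev}$ is surjective already on $R_1$, where its kernel is $\mathbb C\phi$. By dimension, its kernel on $R_n$ is $R_{n-1}\phi$.

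The differential of multiplication is $(\dot\psi,\dot\phi)\mapsto\dot\psi\phi+\psi\dot\phi$. Modulo $R_{n-1}\phi$ it becomes $\dot\phi\mapsto\psi(s_0)\,\mathrm{ev}(\dot\phi)$. Hence, as a function of $\psi$, $J(\psi,\phi)$ is a nonzero multiple of $\det\psi(s_0)$. The same is true of the resultant.

The ratio of the two sides of (3) is therefore a nonzero rational function of $\phi$ alone, homogeneous of degree $0$. It is regular wherever $\det\phi\neq0$, because $\psi$ can then be chosen to make the resultant nonzero. By (1), the locus $\det\phi=0$ has codimension two in $R_1$. So the ratio is constant, which proves (3).

Now pull back $\mathrm{vol}_{R_n}=\nu\wedge\det^*\mathrm{vol}_{P_n}$ by multiplication. With $\delta=\det\times\det$, this gives
$$J\,\iota_\varepsilon(\mathrm{vol}_{R_{n-1}}\wedge\mathrm{vol}_{R_1})\doteq \mathrm{mult}^*\nu\wedge\delta^*\big(\operatorname{Res}\cdot\,\iota_\varepsilon(\mathrm{vol}_{P_{n-1}}\wedge\mathrm{vol}_{P_1})\big).$$
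Wedge both sides with $\delta^*\tau$, where $\tau$ is a local 1-form with $\tau(\varepsilon)=1$. Using $\delta_*\varepsilon=2\varepsilon$ and (3), we get
$$\mathrm{vol}_{R_{n-1}}\wedge\mathrm{vol}_{R_1}\doteq\mathrm{mult}^*\nu\wedge\delta^*(\mathrm{vol}_{P_{n-1}}\wedge\mathrm{vol}_{P_1}).$$
This is the required identity of residue forms. ∎

## 3. A symmetric model for a product of elliptic curves

Let $n\ge2$. For $\mathbf A,\mathbf B\in\mathbb C$ and $D\in P_n$, let $\widehat W$ be the scheme of triples $(\phi,x,y)\in M_n\times\mathbb C^2$ with $r\neq0$ and
$$\det\phi=D,\qquad \operatorname{tr}\phi(0)=x^3-3\mathbf Ax,\qquad\operatorname{tr}\phi(1)=y^2-2\mathbf B.\tag{4}$$
The group $H$ of constant invertible matrices $\left(\begin{smallmatrix}a&b\\0&1\end{smallmatrix}\right)$ acts freely by conjugation. It rescales $r$ and adds multiples of $r$ to $p$. Put
$$W=W(\mathbf A,\mathbf B,D)=\widehat W/H.$$
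Eliminating $q$ and writing $t=\operatorname{tr}\phi$, we see that $W$ is the scheme of tuples
$$[r]\in\mathbb P(P_k),\qquad p\in P_m/\mathbb Cr,\qquad t\in P_m,\qquad x,y\in\mathbb C$$
that satisfy
$$p(t-p)=D\ \text{ in }P_n/rP_{k+1},\qquad t(0)=x^3-3\mathbf Ax,\qquad t(1)=y^2-2\mathbf B.\tag{5}$$
Here $\mathbb P$ denotes the space of lines. For $n=2$ this is Inose's surface.

Let $\widehat\Omega$ be the residue form of the equations (4), defined where their differentials are independent. Contract it with the vector fields of a fixed basis of $\mathfrak h=\operatorname{Lie}H$. The group $H$ acts on both $\det M_n$ and $\bigwedge^2\mathfrak h$ by the character $a$. So the contracted form is invariant, and descends to an $n$-form $\Omega$ on the corresponding open subset of $W$.

Now let
$$E:\ y^2=x^3-3Ax+2B,\qquad AB(A^3-B^2)\neq0,\qquad\omega=dx/y.$$
Let $\widetilde E$ be the smooth projective model of the curve
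$$\xi\xi'=A,\qquad\eta\eta'=B,\qquad\xi^3+\xi'^3=\eta^2+\eta'^2.$$
The formulas $x=\xi+\xi'$, $y=\eta+\eta'$ make it a $(\mathbb Z/2)^2$-cover of $E$. It is connected, because $x^2-4A$ and $y^2-4B$ have disjoint nonempty sets of simple zeros on $E$.

Given $n$ such curves $E_i$, put
$$\mathbf A=\prod A_i,\qquad\mathbf B=\prod B_i,\qquad D=\prod d_i,\qquad d_i=A_i^3(1-s)+B_i^2s.\tag{6}$$
**The pair $(W,\Omega)$ does not depend on the order of the curves.** Let $\rho:\prod\widetilde E_i\to\prod E_i$ be the product of the covers.

**Proposition 3.1.** *Suppose that the $E_i$ have distinct $j$-invariants. There is a rational map $\mu:\prod\widetilde E_i\dashrightarrow W$, given by universal formulas, with the following properties.*

1. *The equations (4) have independent differentials over a general point of the image, and $\mu$ is generically étale.*
2. *The form $\mu^*\Omega$ is holomorphic.*
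3. *Its trace satisfies $\rho_*\mu^*\Omega\doteq\omega_1\wedge\dots\wedge\omega_n$.*

*Proof.* **One curve.** Substituting $(\alpha,\alpha',\beta,\beta')=(\xi_i^3,\xi_i'^3,\eta_i^2,\eta_i'^2)$ in (1) gives a non-constant map $\phi_i:\widetilde E_i\dashrightarrow V_{d_i}$. We have
$$\xi^3-\xi'^3=(\xi-\xi')(x^2-A),\qquad\eta^2-\eta'^2=(\eta-\eta')y,\tag{7}$$
and $dt=3(x^2-A)\,dx$. So (2) gives
$$\phi_i^*\nu_{d_i}\doteq\nu_i:=\frac{\omega_i}{(\xi_i-\xi_i')(\eta_i-\eta_i')}.$$

Let $\zeta_0=e^{2\pi\sqrt{-1}/12}$. The automorphism
$$(\xi,\xi',\eta,\eta')\mapsto(\zeta_0^2\xi,\ \zeta_0^{-2}\xi',\ \zeta_0^3\eta,\ \zeta_0^{-3}\eta')$$
of $\widetilde E_i$ sends $\phi_i$ to $-\phi_i$, and hence, by (2), $\nu_i$ to $-\nu_i$. The four forms
$$\xi_i\eta_i\nu_i,\qquad\xi_i\eta_i'\nu_i,\qquad\xi_i'\eta_i\nu_i,\qquad\xi_i'\eta_i'\nu_i\tag{8}$$
are eigenvectors with distinct eigenvalues. Their signed sum is the holomorphic form $\omega_i$. So each of them is holomorphic.

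**The map.** Put $\zeta=1$ if $n$ is odd and $\zeta=\zeta_0$ if $n$ is even. Set
$$\phi=\zeta^6\phi_1\cdots\phi_n,\quad \xi=\zeta^2\prod\xi_i,\quad\xi'=\zeta^{-2}\prod\xi_i',\quad\eta=\zeta^3\prod\eta_i,\quad\eta'=\zeta^{-3}\prod\eta_i'.$$
Then $\phi\in V_D$, $\xi\xi'=\mathbf A$ and $\eta\eta'=\mathbf B$. The eigenvalues $(\alpha,\alpha',\beta,\beta')$ of $\phi$ are $(\xi^3,\xi'^3,\eta^2,\eta'^2)$. Hence $(\phi,\ \xi+\xi',\ \eta+\eta')$ satisfies (4).

By Lemma 2.2, the matrices $\phi$ sweep out an $n$-dimensional subset of $V_D$. The locus $r=0$ in $V_D$ has dimension at most $k+1<n$. Indeed, $pp'=D$ leaves one parameter, and $l_0=l_1=0$ leaves $k$ parameters for $q$. So $r\ne0$ generically, and we obtain the rational map $\mu$.

The functions $\alpha/\alpha'$ and $\beta/\beta'$ are non-constant. So $(x^2-\mathbf A)y\neq0$ generically, by (7). Together with Lemma 2.2, this shows that the equations (4) have independent differentials at a general image point.

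**The form.** At such a point, $\widehat\Omega$ is, up to a constant, the residue form of $\det:M_n\to P_n$ divided by $(x^2-\mathbf A)y$. For $\phi\in R_n$ and $U\in\mathfrak h$ we have
$$l_0([U,\phi])=(\alpha-\alpha')\,e_0\wedge Ue_0,\qquad l_1([U,\phi])=(\beta-\beta')\,e_1\wedge Ue_1.$$
The map $U\mapsto(e_0\wedge Ue_0,\ e_1\wedge Ue_1)$ is an isomorphism $\mathfrak h\to\mathbb C^2$. So contracting $\mathrm{vol}_{M_n}$ with a basis of $\mathfrak h$ and restricting to $R_n$ gives a nonzero constant times $(\alpha-\alpha')(\beta-\beta')\,\mathrm{vol}_{R_n}$. These vector fields are tangent to the fibres of $\det$. Therefore
$$\mu^*\Omega\doteq\frac{(\alpha-\alpha')(\beta-\beta')}{(x^2-\mathbf A)\,y}\,\phi^*\nu_D\doteq(\xi-\xi')(\eta-\eta')\,\nu_1\wedge\dots\wedge\nu_n,\tag{9}$$
by (7) and Lemma 2.2.

This form is nonzero, which completes the proof of (1). It is a sum of products of the forms (8), which proves (2).

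Finally, the traces of $\xi_i/(\xi_i-\xi_i')$ and $\xi_i'/(\xi_i-\xi_i')$ under $\xi_i\leftrightarrow\xi_i'$ are $1$ and $-1$. The same holds for the $\eta_i$. So the trace of the right side of (9) is
$$\big(\zeta^2-(-1)^n\zeta^{-2}\big)\big(\zeta^3-(-1)^n\zeta^{-3}\big)\,\omega_1\wedge\dots\wedge\omega_n.$$
The constant is nonzero by the choice of $\zeta$. This proves (3). ∎

On the component of $W$ dominated by $\mu$ we have $\Omega=\mu_*\mu^*\Omega/\deg\mu$. So $\Omega$ is a nonzero holomorphic top form on a smooth projective model of that component. In particular, **that component is not uniruled**.

## 4. Uniruledness

**Lemma 4.1.** *Let $\mathcal Z$ be a Deligne–Mumford stack that is a local complete intersection and has projective coarse space. Let $\pi:\mathcal Z\to\mathbb P^N$, with $N\geq1$, be a morphism such that $\omega_{\mathcal Z}\cong\pi^*\mathcal O(-l)$ for some $l>0$. Let $\mathcal Z_0$ be a component that dominates $\mathbb P^N$ and along which $\mathcal Z$ is generically a smooth scheme. Then $\mathcal Z_0$ is uniruled.*

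*Proof.* Let $Z$ be the coarse space of the normalization of $\mathcal Z_0$. It is a normal projective variety.

By the trace map for the normalization, every regular top form on the normalization is locally a regular multiple of a generator of $\omega_{\mathcal Z}$. So normalization subtracts an effective divisor from the canonical class. Passing to the coarse space subtracts the effective ramification divisor. Thus $-K_Z-l\pi^*\mathcal O(1)$ is $\mathbb Q$-linearly equivalent to an effective divisor.

General complete intersection curves in $Z$ avoid the singular locus, pass through a general point, and are not contracted by $\pi$. They therefore have negative canonical degree. By the criterion of Miyaoka and Mori [MM], a resolution of $Z$ is uniruled. ∎

Let $\chi\geq1$, and take forms on $\mathbb P^N$
$$\mathbf A\in H^0(\mathcal O(4\chi)),\qquad\mathbf B\in H^0(\mathcal O(6\chi)),\qquad D\in H^0(\mathcal O(12\chi))\otimes P_n.$$
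Over an open set on which $\mathcal O(\chi)$ is trivialized, they define a family of schemes $W(\mathbf A,\mathbf B,D)$.

**Proposition 4.2.** *This family is open in a local complete intersection Deligne–Mumford stack $\pi:\mathcal Z\to\mathbb P^N$ with projective coarse space, with all fibres of dimension $n$, and with*
$$\omega_{\mathcal Z}\cong\pi^*\mathcal O(\chi-N-1).$$

*Proof.* Let $h,h'$ be the hyperplane classes on $\mathbb P^N\times\mathbb P(P_k)$. Let $\mathcal F$ and $\mathcal G$ be the bundles with fibres $P_m/\mathbb Cr$ and $P_n/rP_{k+1}$. Both have rank $m$, and
$$c_1(\mathcal F)=h',\qquad c_1(\mathcal G)=(k+2)h'.$$
Let $\mathcal P$ be the weighted projective bundle, taken as a smooth stack, of
$$\mathcal O(-\chi h)\oplus\mathcal O\oplus\mathcal O\oplus(P_m\otimes\mathcal O)\oplus\mathcal F.$$
Its coordinates $z,x,y,t,p$ have weights $1,2,3,6,6$. Put $\lambda=c_1(\mathcal O_{\mathcal P}(1))$. The Euler sequence gives
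$$K_{\mathcal P}=(\chi-N-1)h-(k+2)h'-(12m+12)\lambda.$$

Define $\mathcal Z\subset\mathcal P$ by homogenizing (5):
$$p(t-p)=Dz^{12}\ \text{ in }\mathcal G,\qquad t(0)=x^3-3\mathbf Axz^4,\qquad t(1)=y^2-2\mathbf Bz^6.$$
This is the zero locus of a section of $\mathcal G(12\lambda)\oplus\mathcal O(6\lambda)^{\oplus2}$. The first Chern class of that bundle is $(k+2)h'+(12m+12)\lambda$.

The expected fibre dimension over $\mathbb P^N$ is $(k+2m+3)-(m+2)=n$. Each fibre is the quotient by $H\times\mathbb G_m$, acting with finite stabilizers, of a set of tuples $(\phi,x,y,z)$ with $\det\phi=Dz^{12}$. For each $(\phi,z)$ there are finitely many pairs $(x,y)$. By Lemma 2.1, the fibre has dimension at most $(n+2)+1-3=n$.

So the section is regular, and adjunction gives the formula for $\omega_{\mathcal Z}$. The original family lies in the chart $z\ne0$. ∎

## 5. Proof of Theorem A

The case $n=1$ is the theorem of [BKL], so assume $n\ge2$.

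### 5.1. Reductions

Let $f:X\to C$ be the fibration, $J\to C$ its Jacobian, and $M$ a multisection of degree $e$. Consider
$$\psi:X\dashrightarrow J,\qquad u\mapsto eu-M|_{X_{f(u)}}.$$
Its general fibres are orbits under $e$-torsion translations. Hence $\psi^*\psi_*=e^2$ on $\mathrm{CH}_0(X)$. Also $\psi_*T(X)\subset T(J)$ and $p_g(J)\le p_g(X)$. So the theorem for $J$ implies the theorem for $X$.

We may therefore assume that $X$ is relatively minimal and has a section. Write its Weierstrass equation as
$$y^2=x^3-3Ax+2B,\qquad A\in H^0(C,L^4),\quad B\in H^0(C,L^6).$$
Put $\chi=\deg L\ge0$, and let $g$ be the genus of $C$. Then $p_g(X)=h^0(K_C\otimes L)$. If $\chi>0$, then $f$ has a singular fibre and $p_g=\chi+g-1$. In that case the hypothesis $n>p_g$ becomes
$$N:=n-g\ge\chi.\tag{10}$$

Let $\epsilon:X\to X$ be $f$ followed by the zero section. Define correspondences on $X^n$ by
$$\Pi=(1-\epsilon)^{\times n},\qquad\mathrm{Alt}=\sum_{\sigma}\operatorname{sgn}(\sigma)\,\sigma.$$
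Since $\epsilon_*T(X)=0$, it suffices to prove
$$\mathrm{Alt}\circ\Pi=0\quad\text{on }\mathrm{CH}_0(X^n).\tag{11}$$
We prove (11) in all cases except the product $C\times E$, which is treated directly in §5.3.

The points on which a correspondence vanishes form a countable union of closed subsets [V2, §3.1]. So it suffices to check (11) on very general points.

Write $C^{(n)}$ for the symmetric product. Call a curve in a variety over $C^{(n)}$ *horizontal* if its image in $C^{(n)}$ is not a point.

**Lemma 5.1.** *Assume $\chi>0$. Let $\mu:\mathcal T\to\mathcal W$ and $\rho:\mathcal T\to X^n$ be morphisms of smooth projective varieties over $C^{(n)}$, with $\mu$ surjective and generically finite. Suppose that a general point of $\mathcal W$ lies on a horizontal rational curve. Then $\Pi\,\rho_*\mu^*=0$ on $\mathrm{CH}_0(\mathcal W)$.*

*Proof.* Choose a singular fibre $X_{c_0}$. It is connected and its components are rational. So $u-\epsilon(u)=0$ in $\mathrm{CH}_0(X)$ for all $u\in X_{c_0}$. Hence $\Pi$ kills every point of $X^n$ over the ample divisor $c_0+C^{(n-1)}\subset C^{(n)}$.

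Let $w\in\mathcal W$ lie over this divisor. The class $\mu^*w$ is represented by a cycle on $\mu^{-1}(w)$ [Fu, §8.1]. Therefore $\Pi\rho_*\mu^*w=0$.

Every horizontal rational curve contains such a point $w$. So the homomorphism vanishes on general points, and these generate $\mathrm{CH}_0(\mathcal W)$. ∎

The bundle $L^{\boxtimes n}$ descends to a line bundle $\mathbf L$ on $C^{(n)}$. The symmetric expressions (6) define sections $\mathbf A,\mathbf B,D$ of $\mathbf L^4$, $\mathbf L^6$ and $\mathbf L^{12}\otimes P_n$.

Under (10), a general fibre $S$ of $C^{(n)}\to\operatorname{Pic}^nC$ is a projective space $\mathbb P^N$, and
$$\mathbf L|_S\cong\mathcal O(\chi).\tag{12}$$
Indeed, the construction $L\mapsto\mathbf L$ is multiplicative. It sends $\mathcal O(c)$ to $\mathcal O(c+C^{(n-1)})$, which restricts to $\mathcal O_S(1)$.

### 5.2. Non-constant $j$-invariant

Here $\chi>0$. Trivialize $L$ on a dense open set $C^\circ$ on which $AB(A^3-B^2)\ne0$. Let $U\subset(C^\circ)^n$ be the set of $c=(c_1,\dots,c_n)$ whose fibres $E_{c_i}$ have distinct $j$-invariants.

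The schemes $W$ form a family over $U/\mathfrak S_n$. The products $\prod\widetilde E_{c_i}$ form a family over $U$, which maps to the first family by Proposition 3.1.

Let $\mathcal W$ be a smooth projective model, over $C^{(n)}$, of the closure of the image of this map. Let $\mathcal T$ be a smooth projective model of its source such that
$$\mu:\mathcal T\to\mathcal W,\qquad\rho:\mathcal T\to X^n$$
are morphisms. Both $\mathcal T$ and $\mathcal W$ have dimension $2n$.

**Step 1: rational curves.** Let $S\subset C^{(n)}$ be a general linear system. By (12) and Proposition 3.1(1), each component of $\mathcal W_S$ is birational to a component of the stack $\mathcal Z$ of Proposition 4.2. That component dominates $S$, and $\mathcal Z$ is generically a smooth scheme along it. By (10) and Lemma 4.1, it is uniruled.

The components of a general fibre over $S$ are not uniruled, by the last paragraph of §3. So the covering rational curves are horizontal. Lemma 5.1 gives
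$$\Pi\,\rho_*\mu^*=0\quad\text{on }\mathrm{CH}_0(\mathcal W).\tag{13}$$

**Step 2: the sign.** Fix a very general $c\in U$. Let $W'$ be the fibre of $\mathcal W$ over $\sum c_i$. It is smooth and projective, and we allow it to be disconnected. The form $\Omega$ is holomorphic on it. Put
$$Y_c=\prod E_{c_i}\overset{i}{\hookrightarrow}X^n,\qquad\omega_c=\omega_1\wedge\dots\wedge\omega_n.$$

The fibre of $\mathcal T$ over $\sum c_i$ is the disjoint union of its fibres over the points $\sigma c$. Denote the restrictions of $\mu$ and $\rho$ to these by $\mu_{\sigma c}$ and $\rho_{\sigma c}$. Each permutation gives an isomorphism $\sigma:Y_c\to Y_{\sigma c}$, with
$$\sigma^*\omega_{\sigma c}=\operatorname{sgn}(\sigma)\,\omega_c.$$
Define a correspondence from $W'$ to $Y_c$ by
$$\Gamma=\sum_\sigma\operatorname{sgn}(\sigma)\,\sigma^*\circ(\rho_{\sigma c})_*\circ\mu_{\sigma c}^*.$$
The operator $\Pi$ commutes with permutations, and $\mathrm{Alt}\circ\sigma^*=\operatorname{sgn}(\sigma)\mathrm{Alt}$. So (13) implies
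$$\mathrm{Alt}\circ\Pi\circ i_*\circ\Gamma=0\quad\text{on }\mathrm{CH}_0(W').\tag{14}$$

The form $\Omega$ and the constant $\kappa\ne0$ in Proposition 3.1(3) are the same for all orderings of the $c_i$. Therefore
$$\Gamma(\Omega)=\sum_\sigma\operatorname{sgn}(\sigma)\,\kappa\,\sigma^*\omega_{\sigma c}=n!\,\kappa\,\omega_c\neq0.\tag{15}$$

**Step 3: surjectivity.** Let $\varpi$ be the product of the projectors $\Delta-E_{c_i}\times0-0\times E_{c_i}$. It defines the summand $\bigotimes h^1(E_{c_i})$ of the Chow motive of $Y_c$. On zero-cycles,
$$\Pi\circ i_*=i_*\circ\varpi.$$

Consider the endomorphism $F=\varpi\circ\Gamma\circ{}^t\Gamma\circ\varpi$ of this summand. On holomorphic $n$-forms, $\Gamma$ and ${}^t\Gamma$ are adjoint for the positive definite $L^2$ products. So (15) shows that $F$ is nonzero on the line $H^{n,0}(Y_c)$.

As $c$ is very general, the curves $E_{c_i}$ are pairwise non-isogenous and have no complex multiplication. The Hodge group of their product is then $\mathrm{SL}_2^n$ [Im]. Hence the only Hodge endomorphisms of $\bigotimes H^1(E_{c_i},\mathbb Q)$ are rational scalars. So $F$ is homologically equivalent to a nonzero multiple of $\varpi$.

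Homologically trivial self-correspondences of a product of curves are nilpotent [Ki]. Thus $F$ is an automorphism of the Chow motive $\bigotimes h^1(E_{c_i})$. In particular, $\varpi\circ\Gamma$ maps $\mathrm{CH}_0(W')$ onto $\varpi\,\mathrm{CH}_0(Y_c)$.

Now (14) shows that $\mathrm{Alt}\circ\Pi$ kills every point of $Y_c$. This proves (11).

### 5.3. Constant $j$-invariant

Write $(A,B)=(A_0w^4,B_0w^6)$, where $E:y^2=x^3-3A_0x+2B_0$ is a fixed elliptic curve and $w$ is a multivalued section of $L$. Let $C'\to C$ be the connected cover on which $w$ becomes single-valued. Its Galois group $G$ is a subgroup of the cyclic group $\operatorname{Aut}(E,0)$, and $X$ is birational to $(C'\times E)/G$. Let $\rho:C'^n\times E^n\dashrightarrow X^n$ be the quotient map.

For $u\in E$ put $[u]=(u)-(0)$. Since $E^{(2)}\to E$ is a $\mathbb P^1$-bundle,
$$[u]\times[v]=-[v]\times[u]\quad\text{in }\mathrm{CH}_0(E^2).$$
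Applying $\gamma\times1$, for $\gamma\in G$, gives
$$[\gamma u]\times[v]=-[\gamma v]\times[u]=[u]\times[\gamma v].$$

To prove (11) we must show the vanishing of
$$\Theta(c',u)=\mathrm{Alt}\,\rho_*\big(c'\times[u_1]\times\dots\times[u_n]\big)=\mathrm{Alt}\,\Pi\,\rho_*(c',u).$$
The two identities above show that $\Theta$ is invariant under the following action of $G^n\rtimes\mathfrak S_n$. On $C'^n$ the action is the usual one. On $E^n$, permutations act trivially and $(\gamma_1,\dots,\gamma_n)$ acts by $(\gamma_1\cdots\gamma_n,1,\dots,1)$.

**Case $\chi>0$.** Let $\mu:\mathcal T\to\mathcal W$ be a smooth projective model of the quotient map for this action, chosen so that $\rho$ is a morphism on $\mathcal T$. Then $\mathcal W$ is birational to $\mathcal E\times E^{n-1}$. Here $\mathcal E\to C^{(n)}$ is the Weierstrass fibration with coefficients $A_0\prod w(c_i')^4$ and $B_0\prod w(c_i')^6$, which are constant multiples of $\mathbf A$ and $\mathbf B$.

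By (12) and adjunction, the restriction of $\mathcal E$ to a general linear system has dualizing sheaf pulled back from $\mathcal O(\chi-N-1)$. It is uniruled by Lemma 4.1. The covering rational curves are horizontal, since the general fibre is elliptic. Lemma 5.1 and the invariance of $\Theta$ give
$$(\deg\mu)\,\Theta(c',u)=\mathrm{Alt}\,\Pi\,\rho_*\mu^*\mu_*(c',u)=0.$$

**Case $\chi=0$, $G\neq1$.** Now $C'\to C$ is étale and $L$ is a nontrivial torsion bundle. So $p_g=g-1$ and $n\ge g$. Let $G_0$ be the kernel of the product map $G^n\to G$. Then
$$Q=C'^n/(G_0\rtimes\mathfrak S_n)$$
is a connected étale $G$-cover of $C^{(n)}$. It is pulled back from an isogeny $J'\to\operatorname{Pic}^nC$.

The map $Q\to J'$ is surjective and its fibres are projective spaces. So $\mathrm{CH}_0(Q)=\mathrm{CH}_0(J')$. The group $G$ acts on $J'$ by torsion translations, and hence acts trivially on this Chow group.

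For fixed $u$, the map $\Theta(\cdot,u)$ factors through $\mathrm{CH}_0(Q)$. It is therefore unchanged when $c_1'$ is replaced by $\gamma^{-1}c'_1$, or equivalently when $u_1$ is replaced by $\gamma u_1$. Since $\sum_{\gamma\in G}[\gamma u_1]=0$, we get $\Theta=0$.

**Case $\chi=0$, $G=1$.** Here $X=C\times E$ and $p_g=g$. The group $T(X)$ is generated by the cycles $(c-c_0)\times[u]$. The alternating product of $n$ of them equals
$$\Big(\sum_\sigma(c_{\sigma(1)}-c_0)\times\dots\times(c_{\sigma(n)}-c_0)\Big)\times[u_1]\times\dots\times[u_n].$$
The first factor is pulled back from a class in $\mathrm{CH}_0(C^{(n)})=\mathrm{CH}_0(\operatorname{Jac}C)$. That class is a Pontryagin product of $n>g$ cycles of degree zero, so it vanishes by Bloch's theorem [Bl].

This completes the proof of Theorem A. ∎

## 6. Proofs of the remaining statements

**Proof of Corollary B.** A projective K3 surface of Picard number at least $5$ has an elliptic fibration [Hu, Chapter 11, §1]. This gives (1).

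For (2), note that $(V_n)$ is birationally invariant. Rational and ruled surfaces have $T(X)=0$. Abelian surfaces are covered by [V2, Example 4.40]. Enriques surfaces, bielliptic surfaces and surfaces of Kodaira dimension one all have genus one fibrations.

For (3), every projective K3 surface $X$ is covered by curves of geometric genus one [Hu, Chapter 13, §2]. So there is a dominant rational map $Y\dashrightarrow X$ from a surface with a genus one fibration. The map $T(Y)\to T(X)$ is surjective. Hence $(V_n)$ holds on $X$ for all $n>p_g(Y)$. ∎

**Proof of Corollary C.** Let $\pi_{\rm tr}$ be the transcendental projector of [KMP]. Its image on zero-cycles is $T(X)$, and its image on cohomology is $H^2_{\rm tr}(X)$.

By Theorem A, the correspondence $\mathrm{Alt}\circ\pi_{\rm tr}^{\times n}$ kills $\mathrm{CH}_0(X^n)$. By Bloch–Srinivas [BS], it is rationally equivalent to a cycle supported on $Z\times X^n$ for some divisor $Z\subset X^n$. The image of its transpose on cohomology is $\bigwedge^nH^2_{\rm tr}(X)$, which is therefore supported on $Z$.

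The remaining summands of $\bigwedge^nH^2(X)$ are spanned by sums of products that have a divisor class as a factor. ∎

**Proof of Theorem D.** Let $\epsilon_\ell:X\to X$, for $\ell=1,2$, replace the $\ell$-th coordinate by the origin of its fibre. Each $\epsilon_\ell$ factors through a rational surface. So $(1-\epsilon_1)(1-\epsilon_2)$ is the identity on cycles of degree zero. It also kills every point of a fibre $X_{c_0}$ for which $(X_1)_{c_0}$ is singular. Hence Lemma 5.1 holds, with the same proof, for
$$n=2,\qquad\Pi=\big((1-\epsilon_1)(1-\epsilon_2)\big)^{\times2}.$$

Apply §5.2 to the fibre products of the constructions for $X_1$ and $X_2$. The three steps change as follows.

1. Each $X_\ell$ has $\chi=1$. By Proposition 4.2, the stacks $\mathcal Z_\ell\to\mathbb P^2$ are flat, with relative dualizing sheaf pulled back from $\mathcal O(1)$. Their fibre product is a local complete intersection with dualizing sheaf pulled back from $\mathcal O(1+1-3)$. The fibres carry the holomorphic top form $\Omega_1\wedge\Omega_2$. So Step 1 applies.
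2. The fibre $Y_c$ is now a product of four elliptic curves. The transposition exchanges two pairs of them, so it preserves the top form. Step 2 therefore holds with the trivial character in place of $\operatorname{sgn}$.
3. The two $j$-functions have disjoint nonempty sets of poles, so they satisfy no modular equation. For very general $c$, the four curves are then pairwise non-isogenous and have no complex multiplication. So Step 3 applies.

We conclude that $(1+\sigma)\circ\Pi=0$ on $\mathrm{CH}_0(X^2)$, where $\sigma$ is the transposition. This is the assertion. ∎
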